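\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{{\mathbb R}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\la}{\lambda}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title[Endpoint estimates for Radon transforms along curves]
{Endpoint $L^p$-Sobolev estimates for Radon transforms along curves under a one-sided hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a generalized Radon transform along curves in $\R^n$ maps $L^p$ to the Sobolev space $L^p_{1/p}$ for $2m<p<\infty$ if the left projection of its canonical relation has type at most $m-1$. Nothing is assumed about the right projection. The case $n=3$, $m=2$ is a conjecture of Pramanik and Seeger. In higher dimensions the result extends theorems of Ko, Lee and Oh to variable coefficients. Neither the gain $1/p$ nor the threshold $2m$ can be improved. The proof combines decoupling with a splitting into invariant and oscillatory terms, similar to one used by Chen and Sogge for eigenfunctions, which we carry out on a free nilpotent group. We also obtain a velocity averaging lemma with variable coefficients and a nonlinear restricted projection theorem.
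\end{abstract}

\maketitle

\section{Introduction}

Our aim is to prove sharp $L^p$-Sobolev estimates for averages over curves when only one of the two projections of the canonical relation is under control. On $L^2$, Greenleaf and Seeger~\cite{GS} showed that a fold on one side already gives smoothing. Pramanik and Seeger~\cite{PS2} conjectured that, for curves in three dimensions, such a fold gives the optimal smoothing on $L^p$ for all $p>4$. We shall prove this, together with its analog in every dimension and for singularities of every finite type.

To describe the operators, take an $(n+1)$-dimensional submanifold of a product of two $n$-dimensional manifolds which projects submersively to each factor. In suitable local coordinates, the associated Radon transform is
\begin{equation}\label{1.1}
\cR f(x)=\int \chi(x,s)\,f(S(x,s),s)\,ds,\qquad x\in\R^n,
\end{equation}
where $\chi\in C_0^\infty$, the map $S$ is smooth with values in $\R^{n-1}$, and $S_x$ has rank $n-1$. Let $v(x,s)$ be a smooth vector spanning the kernel of $S_x(x,s)$. Our only hypothesis is that, for some integer $m\ge2$,
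\begin{equation}\label{1.2}
v,\ \partial_sv,\ \dots,\ \partial_s^mv\quad\text{span }\R^n\text{ at every point }(x,s).
\end{equation}
The left projection of the canonical relation is $\pi_L(x,\tau,s)=(x,\xi)$, with $\xi=S_x^T\tau$. Its fibers correspond to the zeros of $s\mapsto\xi\cdot v(x,s)$, so \eqref{1.2} says that $\pi_L$ has type at most $m-1$. For $m=2$ this means that its only singularities are folds.

When $n=3$, Pramanik and Seeger proved that $\cR:L^p\to L^p_{1/p}$ for $p>4$, first for convolution with a nondegenerate curve~\cite{PS1}, and then whenever both $\pi_L$ and the right projection $\pi_R$ have at most folds~\cite{PS2}. If $\pi_R$ is merely of finite type, they obtained a range slightly larger than $p\ge5$. Bentsen~\cite{Be} reached $p>4$ when $\pi_R$ is a blowdown. In higher dimensions, convolution with a nondegenerate curve was treated by Beltran, Guo, Hickman and Seeger~\cite{BGHS} for $n=4$, and by Ko, Lee and Oh~\cite{KLO1} for all $n$, in the range $p>2(n-1)$. The latter authors~\cite{KLO2} also handled the restricted X-ray transforms for which $v$ is independent of $x$.

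The integrand in \eqref{1.1} is, apart from the cutoff, constant along the flow of $v(\,\cdot\,,s)$. Our first result is therefore most naturally stated as a velocity averaging lemma. For $2\le p<\infty$, put
$$\alpha=\min\Bigl(\frac1p,\frac1{2m}\Bigr).$$

\begin{theorem}\label{thm1}
Let $v:\R^n\times[0,1]\to\R^n$ be bounded together with all its derivatives, and suppose that $\sum_{k\le m}|\xi\cdot\partial_s^kv|\ge c_0|\xi|$ for some $c_0>0$. Then, for $2\le p<\infty$ and $\e>0$,
$$\Bigl\|\int_0^1F(\,\cdot\,,s)\,ds\Bigr\|_{L^p_{\alpha-\e}(\R^n)}
\le C\bigl(\|F\|_{L^p(\R^n\times[0,1])}+\|v\cdot\nabla_xF\|_{L^p(\R^n\times[0,1])}\bigr).$$
\end{theorem}

For comparison, the classical averaging lemmas \cite{DLM}, \cite{LPT}, which rest on interpolation with $L^2$, give the exponent $1/(mp)$ for constant coefficients. Our second and main result removes the $\e$ for $\cR$ when $p>2m$.

\begin{theorem}\label{thm2}
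If \eqref{1.2} holds, then $\cR:L^p(\R^n)\to L^p_{1/p}(\R^n)$ for $2m<p<\infty$.
\end{theorem}

Taking $n=3$ and $m=2$ gives the conjecture of Pramanik and Seeger. Taking $m=n-1$ and passing to adjoints shows that the localized X-ray transform along any well-curved complex of lines or geodesics maps $L^q$ to $L^q_{1-1/q}$ for $1<q<\frac{2n-2}{2n-3}$. Sharpness is discussed at the end of the paper.

The obstacle to extending the constant coefficient arguments is that the vector fields $v(x,s)\cdot\nabla$ do not commute. The frequency boxes used in decoupling may then violate the uncertainty principle. A hypothesis on $\pi_R$ gives information about the commutators, and without one they can have any size.

We get around this with a splitting that resembles one in the work of Chen and Sogge~\cite{CS} on geodesic restriction estimates. They separate the terms coming from a stabilizer subgroup, whose mixed Hessian vanishes identically, from the remaining terms, whose mixed Hessian vanishes to finite order in at least one variable. The latter decay like a power of the frequency. The constant in this decay may depend arbitrarily on an auxiliary parameter, because the frequency is chosen afterwards. Our splitting has a similar form and order of choices, with a central commutator in a nilpotent group in the role of the mixed Hessian. The part that is nearly invariant under the center descends to a quotient group, where the splitting is repeated (Lemma~\ref{group}). Each resulting piece obeys a nearly sharp bound on its own range of scales, and this is enough for an induction on scales.

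The use of nilpotent models goes back to Rothschild and Stein~\cite{RS} and, for Radon transforms, to Christ, Nagel, Stein and Wainger~\cite{CNSW}. Measuring smoothness along flows goes back to H\"ormander~\cite{Ho}. Lemma~\ref{flat} is a variant of arguments in \cite{PS1}, \cite{BGHS} and \cite{KLO2}, and the dyadic decomposition in \S3 follows \cite{Co} and \cite{PS2}.

Our last result is a geometric consequence of these estimates.

\begin{theorem}\label{thm3}
Let $U\subset\R^n$ be open, and let $S:U\times(0,1)\to\R^{n-1}$ be as above and satisfy \eqref{1.2}. If $E\subset U$ is a Borel set of Hausdorff dimension larger than $n-1$, then $S(E,s)$ has positive Lebesgue measure for almost every $s$.
\end{theorem}

For nondegenerate families of linear projections this is due to Gan, Guo, Guth, Harris, Maldague and Wang~\cite{G6} when $n=3$, and to Gan, Guo and Wang~\cite{GGW} in general.

\section{Proof of the averaging estimate}

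In this section we prove Theorem~\ref{thm1} in a stronger form, which will be needed later. Norms without a subscript are $L^p$-norms. All intervals $I,J$ are dyadic subintervals of $[0,1]$, and $s_I$ is the left endpoint of $I$. For a family $G_J$ indexed by the intervals of a given length, we write $[G]=(\avg_J\|G_J\|^p)^{1/p}$. Similarly, $[F]=(\int_0^1\|F_s\|^p\,ds)^{1/p}$.

Let $Y_s=v(x,s)\cdot\nabla$. If $|I|=\sigma$ and $H\in W^{1,p}(\R^n)$, set
$$Y_{I,k}=\frac{\sigma^k}{k!}\,\partial_s^kv(x,s_I)\cdot\nabla,\qquad
\|H\|_I=\|H\|+\sum_{k=0}^m\|Y_{I,k}H\|.$$
The spanning hypothesis and Taylor's formula give, for $s\in I$ and for $J\subset I$ of length $\delta\sigma$,
\begin{equation}\label{2.1}
\sigma^m\|\nabla H\|\lesssim\|H\|_I,\qquad \|Y_sH\|\lesssim\|H\|_I,\qquad
\|H\|_I\lesssim\delta^{-m}\|H\|_J.
\end{equation}
We measure smoothness along these vector fields by
$$E_I(G,\rho)=\inf_H\bigl(\|G-H\|+\rho^{-1}\|H\|_I\bigr),\qquad\rho\ge1.$$

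\begin{proposition}\label{prop}
Given $\la\ge2$ and functions $F_s$, $s\in I$, put
$$G_I=\frac1{|I|}\int_IF_s\,ds,\qquad
\mathcal N_I^p=\frac1{|I|}\int_I\bigl(\|F_s\|+\|Y_sF_s\|+\la^{-1}\|\nabla F_s\|\bigr)^p\,ds.$$
Then $E_I(G_I,\rho)\le C_\e\la^\e\rho^{-\alpha}\mathcal N_I$, uniformly in $I$ and $\rho\ge1$.
\end{proposition}

To deduce Theorem~\ref{thm1}, apply this with $I=[0,1]$ and $\rho=\la$ to the Littlewood--Paley pieces $P_\la F_s$. The commutator $[Y_s,P_\la]$ is uniformly bounded on $L^p$, and a function $G$ of frequency about $\la$ satisfies $\|G\|\lesssim E_I(G,\la)$. We can then sum over dyadic $\la$.

The proof of the proposition requires two lemmas. The first concerns constant coefficients. Let $\theta_k=\min(\frac12,\frac{k(k+1)}{2p})$. We fix $c\ge0$, with $c>0$ if $p>2m$, such that
\begin{equation}\label{2.2}
\theta_k\ge k\alpha+(k-1)c,\qquad 1\le k\le m.
\end{equation}
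By the spectrum of a function we mean the support of its Fourier transform.

\begin{lemma}\label{flat}
Let $w:[0,1]\to\R^d$ be smooth. Suppose that, for each $J$ of length $\sigma$, the spectrum of $G_J$ lies in the set where
$$|\xi|\le A,\qquad \max_{k\le m}|\xi\cdot w^{(k)}(s_J)|\ge A^{-1},\qquad \sup_J|\xi\cdot w|\le y.$$
Then
\begin{equation}\label{2.3}
\bigl\|\avg_JG_J\bigr\|\le C\sigma^{-\e}y^\alpha(y/\sigma)^c\,[G].
\end{equation}
The constant depends on $w$ only through bounds for finitely many derivatives.
\end{lemma}

\begin{proof}
We use the decoupling theorem of Bourgain, Demeter and Guth~\cite{BDG}; see \cite{GLYZ} for the formulation with boxes. Identify the frequency space $\R^k$ with the monic polynomials $P$ of degree $k$. The sets $\{\sup_J|P|\le A\sigma^k\}$ are comparable to the usual $\sigma\times\dots\times\sigma^k$ boxes along the curve $t\mapsto(\,\cdot-t)^k$. If the $G_J$ have spectra in these sets, the theorem, interpolated with the trivial $L^2$ and $L^\infty$ bounds, gives
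\begin{equation}\label{2.4}
\bigl\|\avg_JG_J\bigr\|\lesssim\sigma^{\theta_k-\e}[G].
\end{equation}

Now let the frequency space be the polynomials of degree at most $D$. We claim that \eqref{2.4} persists if the spectrum of $G_J$ consists of polynomials with bounded coefficients such that $|P^{(k)}|\gtrsim1$ on $[0,1]$ and $\sup_J|P|\lesssim\sigma^k$. At a cost of $\sigma^{-O(\e)}$, we may restrict to one interval of length about $\sigma^\e$ and localize the coefficients of $P^{(k)}$ to a cube of side $\sigma^\e$. On that interval we then have $P^{(k)}=k!\,a+O(\sigma^\e)$, with a fixed $a$ of size one. For a subinterval $I$ of length $\delta$,
$$(a\delta^k)^{-1}P(s_I+\delta u)=u^k+Q(u)+O(\sigma^\e),\qquad 0\le u\le1,$$
where $Q$ has degree less than $k$ and depends linearly on $P$. Suppose that $J\subset I'\subset I$, with $|I'|=r\delta$ and $r\ge\sigma^{\e/k}$. On the spectrum of $G_J$ we have $\sup_{I'}|P|\lesssim(r\delta)^k$, so $|u^k+Q|\lesssim r^k$ on the rescaled copy of $I'$. Applying \eqref{2.4} in the variables dual to $Q$ therefore decouples $I$ into the intervals $I'$. After $O(1/\e)$ such steps we reach the length $\sigma$, which proves the claim.

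Next we prove \eqref{2.3} when the spectrum of $G_J$ consists of polynomials with bounded coefficients such that
$$\max_{i\le k}|P^{(i)}(s_J)|\gtrsim1,\qquad\sup_J|P|\le y.$$
We use induction on $k\le m$. These conditions force $y\gtrsim\sigma^k$. If $y\gtrsim1$ the triangle inequality suffices, and this covers $k=0$. So let $k\ge1$ and $y\le1$. A smooth cutoff separates the part where $|P^{(k)}(s_J)|$ is small, to which the induction hypothesis applies. After cutting $[0,1]$ into boundedly many intervals and rescaling, we may thus assume that $|P^{(k)}|\gtrsim1$ on $[0,1]$.

Choose a dyadic $\delta_0\in[\sigma,1]$ with $\delta_0\approx y^{1/k}$. Let $\chi_\delta=\prod_{i<k}\chi_0(\delta^{i-k}P^{(i)}(s_J))$, where $\chi_0\in C_0^\infty(\R)$ equals one on a large interval. These multipliers are uniformly bounded on $L^p$, and on the spectrum of $G_J$,
$$1=\chi_{\delta_0}+\sum_{\delta_0<\delta\le1}(\chi_\delta-\chi_{\delta/2}).$$
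For the term with index $\delta$, group the $J$ into intervals $I$ of length $\delta$. Then $\sup_I|P|\lesssim\delta^k$, so our claim decouples these groups with the factor $\delta^{\theta_k-\e}$.

If $\delta=\delta_0$, we use the triangle inequality within each group, and note that $\delta_0^{\theta_k}\lesssim y^\alpha(y/\sigma)^c$ by \eqref{2.2}. If $\delta>\delta_0$, the polynomial $\delta^{-k}P(s_I+\delta u)$ has bounded coefficients, and one of its derivatives of order less than $k$ is of size one at the point corresponding to $s_J$. We may then apply the induction hypothesis within each group, with $\sigma/\delta$ and $y/\delta^k$ in place of $\sigma$ and $y$. The total factor is
$$\sigma^{-\e}\delta^{\theta_k-k\alpha-(k-1)c}\,y^\alpha(y/\sigma)^c.$$
By \eqref{2.2}, summing over $\delta$ costs at most a logarithm, and the induction is complete.

Finally, consider a smooth $w$. We may assume that $\sigma$ is small, and again $y\gtrsim\sigma^m$. At a cost of $\sigma^{-\e}$ we restrict to an interval of length about $\sigma^\e$. There we replace $w$ by its Taylor polynomial of degree $D>m+m/\e$. Then $L\xi=\xi\cdot w$ defines a linear map into the polynomials. Apply the preceding case, for each $x$, to the functions $z\mapsto\phi(z)G_J(x+L^Tz)$, where $\phi\ne0$ is a Schwartz function with sufficiently small spectrum. Integrating the $p$-th powers in $x$ gives \eqref{2.3}.
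\end{proof}

The second lemma contains the splitting described in the introduction. Let $\G_N$ be the free nilpotent group of step $N$ whose Lie algebra has generators $e_0,\dots,e_m$, and put $e(s)=\sum_is^ie_i$. We write $R_gf(x)=f(xg)$ and $R(\mu)=\int R_g\,d\mu(g)$. Let $a_{k,s}$ be the image of $k^{-1}1_{[0,k]}(t)\,dt$ under $t\mapsto\exp(te(s))$.

We shall twice use Calder\'on's transference argument~\cite{Ca}, in the following form. Let $\omega_s$ be measures supported in a ball $B\subset\G_N$ about the identity, for a homogeneous norm, and suppose that $\|\int R(\omega_s)f_s\,ds\|\le A[f]$. Let $T_g$, $g\in B^2$, be operators of norm at most two on another $L^p$ space. Apply the assumed inequality to the functions $g\mapsto1_{B^2}(g)T_gf_s(x)$ and integrate in $x$. Since $|B^2|\le C_N|B|$, we get
\begin{equation}\label{2.5}
\Bigl(\frac1{|B|}\int_B\Bigl\|\iint T_{gh}f_s\,d\omega_s(h)\,ds\Bigr\|^p\,dg\Bigr)^{1/p}\le C_NA[f].
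\end{equation}

\begin{lemma}\label{group}
Let $\psi\in C_0^\infty(\G_N)$ have integral zero, and let $\e>0$ and $K_*\ge1$ be given. There are numbers $K_0,\dots,K_N\ge K_*$, all powers of $4^m$, and compactly supported measures $\mu_0,\dots,\mu_N$, whose sum is the unit mass at the identity, such that
\begin{equation}\label{2.6}
\Bigl\|R(\mu_j)R(\psi)\int_0^1R(a_{k,s})F_s\,ds\Bigr\|\le K_j^\e k^{-\alpha}[F],\qquad 1\le k\le K_j.
\end{equation}
The total variation of each $\mu_j$ is at most a constant depending only on $N$ and $m$.
\end{lemma}

\begin{proof}
We use induction on $N$. If $N=0$, the group is trivial and $\psi=0$. Let $N\ge1$, and let $Z$ be the central subgroup given by the top layer, so that $\G_N/Z=\G_{N-1}$. Apply the induction hypothesis to the push-forward of $\psi$, with $\e/2$ and a sufficiently large $K_*$. This gives $K_0,\dots,K_{N-1}$ and measures on $\G_{N-1}$. We lift these to measures $\tilde\mu_j$ by a continuous section $\iota$ which preserves the identity.

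Choose a Schwartz function $\nu$ on $Z$ with $\hat\nu\in C_0^\infty$ equal to one near the origin, and define $\nu_L$ by $\hat\nu_L(\zeta)=\hat\nu(L\zeta)$. With $\delta_e$ the unit mass at the identity, set
$$\mu_0=\tilde\mu_0*\nu_L+\delta_e-\nu_{1/L},\qquad
\mu_j=\tilde\mu_j*\nu_L\quad(0<j<N),\qquad \mu_N=\nu_{1/L}-\nu_L.$$
These measures add up to $\delta_e$ and have bounded total variation.

Consider first the terms with $j<N$. As $L\to\infty$, the norm of $R(\delta_e-\nu_{1/L})R(\psi)$ tends to zero. Moreover, $f_s=R(\nu_L)F_s$ satisfies $\|R_zf_s-f_s\|=o(1)\|F_s\|$, uniformly for $z$ in a compact subset of $Z$. Apply \eqref{2.5} on $\G_{N-1}$, with $T_g=R_{\iota(g)}$ and with $\omega_s$ the push-forward of $\tilde\mu_j*\psi*a_{k,s}$. If $h\in\G_N$ has image $\bar h$, then $\iota(g\bar h)$ and $\iota(g)h$ differ by an element of $Z$, which here stays in a compact set. Thus the function inside the norm in \eqref{2.5} is
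$$R_{\iota(g)}\int_0^1R(\tilde\mu_j*\psi*a_{k,s})f_s\,ds,$$
up to an error of norm $o(1)[F]$. Hence the left side of \eqref{2.6} is at most $(C_NK_j^{\e/2}k^{-\alpha}+o(1))[F]$. We fix $L$ so large that \eqref{2.6} holds for all $j<N$, with an extra factor $\frac12$ on the right.

For the oscillatory term $\mu_N$, it is enough to show that
\begin{equation}\label{2.7}
\Bigl\|R(\mu_N)R(\psi)\int_0^1R(a_{k,s})F_s\,ds\Bigr\|\le C_Lk^{-\alpha+\e/2}[F]\quad\text{for all }k\ge1.
\end{equation}
The size of $C_L$ does not matter, since we may then choose $K_N$ with $K_N^{\e/2}\ge2C_L$.

The operator $R(\mu_N)$ is a Fourier multiplier in the central variables, with compact support away from $\zeta=0$. If $N\ge2$, the top layer is spanned by the brackets $[e_i,W]$ with $W$ in layer $N-1$. After a finite partition of unity, we may therefore replace $\hat\mu_N$ by a function $b\in C_0^\infty$ for which there is a single $W$ with the following property. If
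$$w(s)=[e(s),W],$$
then $\zeta\cdot w(s)$ is a nonzero polynomial of degree at most $m$ for every $\zeta\in\operatorname{supp}b$. If $N=1$, we take $w(s)=e(s)$ instead.

Decompose $1=\sum_y\beta_{y,s}(\zeta)$ dyadically, where $|\zeta\cdot w(s)|\approx y$ for $1/k<y\lesssim1$, and where $|\zeta\cdot w(s)|\lesssim y$ for the last piece, $y=1/k$. These multipliers are uniformly bounded on every $L^q$ and commute with all the $R_g$. We claim that
\begin{equation}\label{2.8}
\|R(\psi)R(a_{k,s})\beta_{y,s}(D)\|_{L^p\to L^p}\lesssim(ky)^{-1/p}.
\end{equation}
By interpolation with $L^\infty$, only $p=2$ and $y>1/k$ need proof. For $N=1$ this follows from Plancherel's theorem. For $N\ge2$, regard elements of the Lie algebra as skew-adjoint operators on $L^2(\G_N)$. Then $R(\psi)(1+W)$ is bounded, $w(s)$ commutes with $W$, and $e^{-te(s)}We^{te(s)}=W-tw(s)$. If $f$ is in the range of $\beta_{y,s}(D)$, the Cauchy--Schwarz inequality and the spectral theorem give
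$$\|(1+W)^{-1}R(a_{k,s})f\|_2^2\le\frac1k\int_{\R}\|(1+W-tw(s))^{-1}f\|_2^2\,dt\lesssim\frac{\|f\|_2^2}{ky}.$$
This proves \eqref{2.8}.

Now average the functions $b(D)\beta_{y,s}(D)R(\psi)R(a_{k,s})F_s$ over intervals $J$ of length $\sigma\approx y$. On each coset of $Z$, these averages satisfy the hypotheses of Lemma~\ref{flat}, with $Cy$ in place of $y$. The contribution of this $y$ to \eqref{2.7} is therefore
$$\lesssim y^{\alpha-\e/4}(ky)^{-1/p}[F]\lesssim k^{-\alpha+\e/4}[F].$$
There are $O(\log2k)$ values of $y$, so \eqref{2.7} follows.

Finally, we restrict all the $\mu_j$ to one very large ball. This preserves their sum, and the error is absorbed by the spare factor $\frac12$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop}]
Let $M(\sigma)$ be the best constant such that $E_I(G_I,\rho)\le M(\sigma)\rho^{-\alpha}\mathcal N_I$ whenever $|I|=\sigma$ and $\rho\ge1$. The choice $H=G_I$ shows that
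\begin{equation}\label{2.9}
M(\sigma)\lesssim1+\la\sigma.
\end{equation}
In particular, we may assume that $\la$ is as large as we wish.

Fix $\e>0$ and an integer $N\ge(m+1)/\e$. Given $K_*$, we shall find $\sigma_0>0$ and a list of $(m+2)(N+1)$ numbers $K\ge K_*$, all independent of $\la$, such that for large $\la$
\begin{equation}\label{2.10}
M(\sigma)\le C\la^\e+C\sum_KK^{2\e}M(K^{-\frac1{2m}}\sigma),\qquad \la^{-1}\le\sigma\le\sigma_0,
\end{equation}
with $C$ independent of $K_*$. This suffices. Indeed, choose $K_*$ so that $C\sum_KK^{-\e}\le\frac12$. Starting from \eqref{2.9} for $\sigma\approx\la^{-1}$, induction on $\sigma$ gives $M(\sigma)\le C'\la^\e(\la\sigma)^{6m\e}$ in the range of \eqref{2.10}. For $\sigma>\sigma_0$, the last inequality in \eqref{2.1} gives $M(\sigma)\lesssim\sigma_0^{-m}M(\sigma_0)$.

To prove \eqref{2.10}, fix $I$ of length $\sigma\ge\la^{-1}$ and normalize $\mathcal N_I=1$. If $\rho\le\la^\e$, then $E_I(G_I,\rho)\le\|G_I\|\le\la^\e\rho^{-\alpha}$. So let $\rho\ge\la^\e$.

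Identify the Lie algebra of $\G_N$ with the Lie polynomials of degree at most $N$. Substituting $\rho^{-1}Y_{I,i}$ for $e_i$ turns such a polynomial $X$ into a vector field $X^\natural$ on $\R^n$. Let $T_{\exp X}$ be composition with the time-one flow of $X^\natural$, and put $T(\mu)=\int T_g\,d\mu(g)$. For $g,h$ in a fixed compact set and $\la$ large, $T_g$ and its inverse have norm at most two, and
\begin{equation}\label{2.11}
\|T_gT_hH-T_{gh}H\|\lesssim|\log g|\,\rho^{-N-1}\|\nabla H\|.
\end{equation}
To see this, note that the two diffeomorphisms involved are $C^1$-close to the identity and coincide when $\log g=0$. By the Campbell--Hausdorff formula, their Taylor expansions in $1/\rho$ agree through order $N$. Integrating $\nabla H$ along the straight-line homotopy between them gives \eqref{2.11}. The bounds are uniform in $I$, since the $Y_{I,i}$ are bounded in $C^\infty$.

Fix $\phi\in C_0^\infty(\G_N)$ with integral one, and let $\Pi_\rho=T(\phi)$. Then $\Pi_\rho G_I\to G_I$ as $\rho\to\infty$. By homogeneity, $\Pi_{2\rho}-\Pi_\rho=T(\psi)$ for a fixed $\psi$ with integral zero. Differentiating \eqref{2.11} in $g$ shows that $\rho^{-1}Y_{I,i}\Pi_\rho G_I$ also has the form $T(\psi)G_I$ with $\int\psi=0$, up to an error $O(\rho^{-N-1}\la)=O(\rho^{-1})$. We take $H=\Pi_\rho G_I$ in the definition of $E_I$ and write $G_I-H$ as a telescoping series. It then suffices to bound $\rho^\alpha\|T(\psi)G_I\|$ by the right side of \eqref{2.10}, for all $\rho\ge\la^\e$ and for these $m+2$ functions $\psi$.

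Apply Lemma~\ref{group} to each $\psi$, and write $T(\psi)=\sum_jT(\mu_j)T(\psi)$. Fix $j$, and put
$$K=K_j,\qquad\delta=K^{-\frac1{2m}},\qquad\Lambda=T(\mu_j)T(\psi).$$
We take $\sigma_0$ to be the least of the numbers $\delta^m$ that occur. What remains to be shown is
\begin{equation}\label{2.12}
\|\Lambda G_I\|\lesssim K^{2\e}\rho^{-\alpha}M(\delta\sigma).
\end{equation}
From now on, implicit constants are independent of $K_*$, while $C_*$ may depend on it.

Let $A_{k,u}=T(a_{k,u})$. By \eqref{2.5}, \eqref{2.6} and \eqref{2.11}, for any functions $D_u$ and $1\le k\le K$,
$$\Bigl\|\Lambda\int_0^1A_{k,u}D_u\,du\Bigr\|\lesssim K^\e k^{-\alpha}[D]+C_*\rho^{-N-1}[\nabla D].$$
For dyadic $k$ we have the identity
$$D_u=(D_u-A_{1,u}D_u)+\sum_{1\le l<k}\tfrac12A_{l,u}\bigl(D_u-T_{\exp(le(u))}D_u\bigr)+A_{k,u}D_u,$$
where $l$ is dyadic as well. Since $\|D_u-T_{\exp(te(u))}D_u\|\lesssim t\|e(u)^\natural D_u\|$ for $0\le t\le K$, it follows that
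\begin{equation}\label{2.13}
\Bigl\|\Lambda\int_0^1D_u\,du\Bigr\|\lesssim K^\e k^{-\alpha}\bigl([D]+k[e(u)^\natural D_u]\bigr)+C_*\rho^{-N-1}[\nabla D].
\end{equation}

Now $G_I$ is the average of the $G_J$ over the intervals $J\subset I$ of length $\delta\sigma$. Put $b_J=M(\delta\sigma)\mathcal N_J$, so that $\avg b_J^p=M(\delta\sigma)^p$. For dyadic $1\le k\le K$, the definition of $M(\delta\sigma)$ provides $H_{J,k}$ with
\begin{equation}\label{2.14}
\|G_J-H_{J,k}\|+(k/\rho)\|H_{J,k}\|_J\le2(k/\rho)^\alpha b_J.
\end{equation}
By \eqref{2.1} and our choice of $N$,
$$\rho^{-N-1}\|\nabla H_{J,k}\|\le C_*\rho^{-N}\la^m\rho^{-\alpha}b_J\le C_*\la^{-1}\rho^{-\alpha}b_J.$$
Hence all error terms involving gradients are harmless for large $\la$. We split
$$G_J=(G_J-H_{J,1})+\sum_{1\le k<K}(H_{J,k}-H_{J,2k})+H_{J,K}.$$
By \eqref{2.14}, the first term contributes $O(\rho^{-\alpha}M(\delta\sigma))$ to \eqref{2.12}.

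For a term in the sum, let $D_u=H_{J,k}-H_{J,2k}$ when $s=s_I+\sigma u\in J$. The field $\rho\,e(u)^\natural$ differs from $Y_s$ by a field of size $O(\sigma^{m+1})$, and $\sigma^{m+1}\le(\delta\sigma)^m$. So \eqref{2.1} and \eqref{2.14} give
$$\|D_u\|+k\|e(u)^\natural D_u\|\lesssim(k/\rho)^\alpha b_J.$$
By \eqref{2.13}, each of these $\log_2K$ terms contributes $O(K^\e\rho^{-\alpha}M(\delta\sigma))$.

For the last term we use $\int\psi=0$. Every element of $\operatorname{supp}\psi$ is a product of boundedly many factors $\exp(te_i)$ with $t$ bounded (see \cite[Chapter 1]{FS}). Thus \eqref{2.11} and \eqref{2.1} give, apart from a gradient error,
$$\|T(\psi)H_{J,K}\|\lesssim\rho^{-1}\|H_{J,K}\|_I\lesssim\delta^{-m}K^{\alpha-1}\rho^{-\alpha}b_J\le\rho^{-\alpha}b_J,$$
because $\delta^{-m}=K^{1/2}$ and $\alpha\le\frac12$. This proves \eqref{2.12}, and with it Proposition~\ref{prop} and Theorem~\ref{thm1}.
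\end{proof}

\section{Proof of the endpoint estimate}

We now prove Theorem~\ref{thm2}. Here $p>2m$, so $\alpha=1/p$ and $c>0$. By a partition of unity and a linear change of $s$, we may assume that $\chi$ is supported in the product of a small ball with $(0,1)$. We may also assume that $\det S_{x'}\ne0$ near the closure of this set, where $x=(x',x_n)$. Composing $v$ in $x$ with a smooth map into a slightly larger ball, equal to the identity on the original one, we extend $v$ so that the hypotheses of Theorem~\ref{thm1} hold.

Let $\beta\in C_0^\infty((\frac12,2))$ satisfy $\sum_j\beta(2^{-j}t)=1$ for $t>0$. Given an amplitude $a(x,s,\tau)$, define
$$\cR_\la[a]f(x)=\Bigl(\frac\la{2\pi}\Bigr)^{n-1}\iiint e^{i\la\tau\cdot(S(x,s)-y')}a\,\chi(x,s)\beta(|\tau|)f(y',s)\,dy'\,d\tau\,ds,$$
and let $\cR_\la=\cR_\la[1]$. We claim that it is enough to prove, for every $2m<p<\infty$, that
\begin{equation}\label{3.1}
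\|\cR_\la f\|\lesssim\la^{-1/p}\|f\|.
\end{equation}

This reduction uses the following special case of a theorem of Pramanik, Rogers and Seeger \cite[Theorem 1.1]{PRS}. Let $1<q<p<\infty$, and let $T_j$, $j\ge1$, be operators with kernels $K_j$, of norm $O(2^{-j/p})$ on $L^p$ and $O(2^{-j/q})$ on $L^q$. Suppose that for each cube $Q$, of diameter $r$, there is a set $\mathcal E_Q$ of measure $O(\max(r^{n-1},r^n))$ such that
$$\sup_{x\in Q}\int_{\R^n\setminus\mathcal E_Q}|K_j(x,y)|\,dy\lesssim\max\bigl((2^jr)^{-1},2^{-j}\bigr)\quad\text{if }2^jr\ge1.$$
If $P_j$ is convolution with $2^{jn}\zeta(2^j\,\cdot\,)$, where $\zeta$ is a Schwartz function, then
$$\Bigl\|\Bigl(\sum_j|2^{j/p}P_jT_jf_j|^2\Bigr)^{1/2}\Bigr\|\lesssim\Bigl(\sum_j\|f_j\|^p\Bigr)^{1/p}.$$

We take $T_j=\cR_{2^j}$ and $2m<q<p$. If $r\le1$ and $Q$ contains a point $x_Q$ of the $x$-support of $\chi$, let $\mathcal E_Q=\{(y',s):|y'-S(x_Q,s)|\le Cr,\ 0\le s\le1\}$. If $r>1$, a fixed large ball will do. Choose $\hat\zeta\in C_0^\infty(\R^n\setminus0)$ equal to one on a large annulus, so that $T_j-P_jT_j$ is negligible by integration by parts. Let $f_j$ be enlarged Littlewood--Paley pieces of $f$ in $y'$. Then $T_jf_j=T_jf$, and $\sum\|f_j\|^p\lesssim\|f\|^p$ since $p\ge2$. Littlewood--Paley theory now gives Theorem~\ref{thm2}, as the low frequencies contribute a smooth function.

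To prove \eqref{3.1}, write $\xi=S_x^T\tau$ and $h=\xi\cdot\partial_sv$. The mixed Hessian of $\Phi=\tau\cdot S(x,s)$ with respect to $x$ and $z=(\tau,s)$ has $n-1$ columns spanning $v^\perp$, and its last column is $\partial_s\xi$. Since $\xi\cdot v=0$, we have
$$|\det\Phi_{xz}|\approx|v\cdot\partial_s\xi|=|h|.$$
Fix a small $\eta=\eta(n,m)>0$, and let $\kappa_0\approx\la^{-\eta}$ be dyadic. Where $|h|\lesssim\kappa_0$ we shall use Proposition~\ref{prop}. Elsewhere we need the following lemma. It is a version of an estimate of Comech~\cite{Co} in which a small loss replaces the finite type hypothesis. For the semiclassical calculus used below, see \cite{Z}.

\begin{lemma}\label{L2}
Let $\kappa_0\le\kappa\lesssim1$. If $a$ is supported where $|h|\approx\kappa$ and $\partial^\gamma a=O(\kappa^{-2|\gamma|})$ for all $\gamma$, then $\|\cR_\la[a]\|_{L^2\to L^2}\le C_\e\kappa^{-\e}(\la\kappa)^{-1/2}$.
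\end{lemma}

\begin{proof}
By Plancherel's theorem in $y'$, we must show that the operator $T$ with kernel $e^{i\la\Phi(x,z)}a\chi\beta$ has norm $O(\la^{-n/2}\kappa^{-1/2-\e})$. Write $T=\sum T_Q$, using a smooth partition of unity subordinate to cubes $Q$ in $(x,z)$ whose side $r$ is a small multiple of $\kappa^2$.

Let $M_Q$ be the value of $\Phi_{zx}$ at the center of a cube meeting the support of the kernel. Then $\|M_Q^{-1}\|\lesssim\kappa^{-1}$, so $|\Phi_z(x,z)-\Phi_z(\tilde x,z)|\approx|M_Q(x-\tilde x)|$ on $Q$. The higher $z$-derivatives of this difference are $O(\kappa^{-1}|M_Q(x-\tilde x)|)$. Integration by parts bounds the kernel of $T_QT_Q^*$ by $Cr^n(1+\la r|M_Q(x-\tilde x)|)^{-n-1}$. Hence, by Schur's test,
$$\|T_Q\|_{L^2\to L^2}\lesssim\la^{-n/2}\kappa^{-1/2}.$$

The maps $\pi_L=(x,\Phi_x)$ and $\pi_R=(z,-\Phi_z)$ are diffeomorphisms on $4Q$. Take a bump function supported in $3Q$ and equal to one on $2Q$, and transport it by $\pi_L$ and by $\pi_R$. Let $A_Q$ and $B_Q$ be the quantizations of the resulting symbols, with semiclassical parameter $1/\la$. Each derivative of these symbols costs at most $\kappa^{-C}$, and there are $O(\kappa^{-4n})$ cubes. If $\eta$ is small, it follows that $T_Q=A_QT_QB_Q+O(\la^{-\infty})$. It also follows that the $L^2$ operator norms of $\sum A_QA_Q^*$ and $\sum B_Q^*B_Q$ are $O(1+\mathfrak n)$, where $\mathfrak n$ bounds the number of points of $\bigcup4Q$ in a fiber of $\pi_L$ or $\pi_R$. By the Cauchy--Schwarz inequality,
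$$\|T\|_{L^2\to L^2}\lesssim(1+\mathfrak n)\la^{-n/2}\kappa^{-1/2}.$$

Since $\det S_{x'}\ne0$, each fiber of $\pi_L$ lies on a curve parameterized by $s$, and each fiber of $\pi_R$ lies on a curve parameterized by $x_n$. On this curve, the fiber is the zero set of a function $g$ with bounded derivatives and $|g'|\approx|h|$. If an interval of length $d$ contains $l+1$ zeros of $g$, then Rolle's theorem gives $|g'|\le C_ld^l$ on it. Since $|h|\approx\kappa$ on $\bigcup4Q$, we conclude that $\mathfrak n=O(\kappa^{-1/l})$ for every $l$.
\end{proof}

We now decompose $\cR_\la$. For an interval $J$ of length $\kappa_0$, let
$$q_J(x,\xi)=\bigl(\kappa_0^k\,\xi\cdot\partial_s^kv(x,s_J)/k!\bigr)_{0\le k\le m}.$$
If $s\in J$ and $\xi=S_x^T\tau$, then $|q_J|\gtrsim\kappa_0^m$, and Taylor's formula gives
$$|q_J|+\kappa_0^2\approx\kappa_0(|h|+\kappa_0).$$
Hence, if $C_0$ is a large dyadic constant, we have for $s\in J$
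\begin{equation}\label{3.2}
1=\sum_{\kappa_0^m\lesssim y\le C_0\kappa_0^2}\beta(|q_J|/y)+\sum_{\kappa_0\le\kappa\lesssim1}b_J\,\beta(|h|/\kappa).
\end{equation}
Here the sums are dyadic, and $b_J=\sum_{y>C_0\kappa_0^2}\beta(|q_J|/y)$.

If $\kappa/\kappa_0$ exceeds a large constant, then $b_J=1$ on the support of $\beta(|h|/\kappa)$. For these terms we drop $b_J$ and regroup $[0,1]$ into intervals of length about $\kappa$. Each term in \eqref{3.2} thus gives a function
$$\sum_{|J|=\sigma}U_J,\qquad U_J=\cR_\la[a_J]f_J,\qquad f_J(y',s)=1_J(s)f(y',s).$$
For the first sum, $\sigma=\kappa_0$. For the second, $\sigma\approx\kappa$, and we put $y=\kappa^2$. In both cases, $\sup_{s'\in J}|\xi\cdot v(x,s')|\lesssim y$ on the support of the integrand defining $U_J$.

We claim that
\begin{equation}\label{3.3}
\Bigl\|\sum_JU_J\Bigr\|\lesssim\sigma^{\frac1p-1-\e}y^{\frac1p}(y/\sigma)^c\Bigl(\sum_J\|U_J\|^p\Bigr)^{\frac1p}+\la^{-1}\|f\|.
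\end{equation}
Since $y\gg\la^{-1/4}$, we can prove this by freezing coefficients. Let $\varphi$ be a Schwartz function with compact spectrum and $|\varphi|\ge1$ on the unit cube. For $x_0\in\la^{-1/2}{\mathbb Z}^n$ near the $x$-support of $\chi$, consider $\varphi(\la^{1/2}(x-x_0))U_J(x)$. Integration by parts in $x$ shows that, up to an $L^p$ error $O(\la^{-\infty})\|f\|$, this function has spectrum in
$$\{\la\xi:\ |\xi|\approx1,\ \sup_{s\in J}|\xi\cdot v(x_0,s)|\lesssim y\}.$$
We apply Lemma~\ref{flat} with $w=v(x_0,\cdot\,)$, take $p$-th powers, and sum over $x_0$. This gives \eqref{3.3}.

Consider a term from the second sum in \eqref{3.2}. For fixed $(x,s)$, each factor of $a_J$ is a fixed bump function, or one minus such a function, composed with a linear map of $\tau$. So $a_J$ is the Fourier transform of a measure of bounded total variation, and $\|U_J\|_\infty\lesssim\kappa\|f_J\|_\infty$. Interpolating with Lemma~\ref{L2}, we find that
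$$\|U_J\|\lesssim\kappa^{1-\frac3p-\e}\la^{-\frac1p}\|f_J\|.$$
By \eqref{3.3}, this term contributes $O(\kappa^{c-2\e}\la^{-1/p}+\la^{-1})\|f\|$. If $2\e<c$, the sum over $\kappa$ obeys \eqref{3.1}.

Finally, consider a term from the first sum. Let $B=b(x,D/\la)$, where $b$ is the product of $\beta(|q_J(x,\xi)|/y)$ with a fixed compactly supported cutoff that equals one near all the relevant $(x,\xi)$. The operator $B$ is uniformly bounded on $L^\infty$, by the remark just made about bump functions, and on $L^2$, by the Calder\'on--Vaillancourt theorem. It is therefore uniformly bounded on $L^p$. We can also write $b=y^{-1}\sum_kb_kq_{J,k}$, where the $b_k$ are symbols of the same kind and $q_{J,k}$ is the symbol of $(i\la)^{-1}Y_{I,k}$ for $I=J$. The symbolic calculus yields
$$\|U_J-B\cR_\la f_J\|\lesssim\la^{-1/2}\|f_J\|,\qquad
\|BH\|\lesssim(\la y)^{-1}\|H\|_J+\la^{-1/2}\|H\|.$$
Indeed, the remainders have amplitudes which, together with $n+1$ frequency derivatives, are $O(\la^{-1}\kappa_0^{-C})$. Schur's test bounds them by $O(\la^{-1/2})$ if $\eta$ is small.

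Now $\cR_\la f_J=\int_JF_s\,ds$, where $F_s(x)=\chi(x,s)(\beta(|D_{y'}|/\la)f)(S(x,s),s)$. Since $Y_sS(\,\cdot\,,s)=0$, these functions satisfy $\mathcal N_J\lesssim\sigma^{-1/p}\|f_J\|$. Proposition~\ref{prop}, with $\rho=\la y$, therefore gives
$$\|U_J\|\lesssim E_J(\cR_\la f_J,\la y)+\la^{-\frac12}\|f_J\|
\lesssim\sigma^{1-\frac1p}\la^\e(\la y)^{-\frac1p}\|f_J\|.$$
In the last step we used that $p>4$ and that $\eta$ is small. Since $y/\sigma\lesssim\kappa_0$, inequality \eqref{3.3} bounds the total contribution of these terms by $C(\la^{-1/p+2\e}\kappa_0^c+\la^{-1}\log\la)\|f\|$. Choosing $2\e<c\eta$, we obtain \eqref{3.1}, and Theorem~\ref{thm2} is proved. \qed

\section{An application to nonlinear projections}

It remains to prove Theorem~\ref{thm3}. By Frostman's lemma, there is a probability measure $\mu$ on a compact subset of $E$ such that $\mu(B(x,r))\lesssim r^a$ for some $a>n-1$. Its Littlewood--Paley pieces satisfy $\|P_\la\mu\|_1\lesssim1$ and $\|P_\la\mu\|_\infty\lesssim\la^{n-a}$. Hence $\|P_\la\mu\|_{p'}\lesssim\la^{(n-a)/p}$, and so $\mu\in L^{p'}_{-1/p}$.

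Fix $p>2m$, and take $\chi(x,s)=\chi_1(x)\chi_2(s)$ in \eqref{1.1}, with $\chi_1=1$ on the support of $\mu$. By Theorem~\ref{thm2},
$$\Bigl|\iint\chi_2(s)f(S(x,s),s)\,d\mu(x)\,ds\Bigr|\lesssim\|f\|_{L^p},\qquad f\in C_0^\infty(\R^n).$$
If $\mu_s$ is the image of $\mu$ under $S(\,\cdot\,,s)$, this says that the measure $\chi_2(s)\,d\mu_s\,ds$ has a density in $L^{p'}$. Since $\chi_2\in C_0^\infty((0,1))$ is arbitrary, $\mu_s$ is absolutely continuous for almost every $s$. It is a probability measure carried by $S(E,s)$, so this set has positive measure. \qed

\bigskip
\noindent{\bf Remark.}
The standard examples (compare \cite{PS1}, \cite{KLO2}) show that the exponents are sharp. Suppose that $\cR:L^p\to L^p_a$, where $p\ge2$, $0<a<1$, and $\chi\ge0$ does not vanish identically.

First let $f$ be a bump function on the $\la^{-1}$-neighborhood of the curve associated with a point $x_0$, where $\chi(x_0,\cdot\,)\not\equiv0$. Then $\|f\|_p\approx\la^{-(n-1)/p}$ and $\cR f\approx1$ for $|x-x_0|\ll\la^{-1}$. By \eqref{1.2}, $\cR f$ is small where $|x-x_0|$ is a large multiple of $\la^{-1}$. Thus $\|\cR f\|_{L^p_a}\gtrsim\la^{a-n/p}$, which forces $a\le1/p$.

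Next take $n=m+1$ and $S=x'-x_n(s,\dots,s^m)$, so that $v=(s,\dots,s^m,1)$. For intervals $J$ of length $\sigma=\la^{-1/m}$, define $\xi_J$ by $\xi_J\cdot v(s)=\la(s-s_J)^m$. Let $f(y',s)=e^{i\xi_J'\cdot y'}$ for $s\in J$ and $y'$ in a large ball, and let $f=0$ elsewhere. Then $\cR f$ is a sum of about $\sigma^{-1}$ waves of amplitude $\sigma$, whose frequencies have size $\la$ and are $\la\sigma$-separated. So $\|\cR f\|_{L^p_a}\gtrsim\|\cR f\|_{L^2_a}\approx\la^a\sigma^{1/2}$, which forces $a\le1/(2m)$.

Consequently, $\alpha$ cannot be increased in Theorem~\ref{thm1}, and Theorem~\ref{thm2} fails in general for $2\le p<2m$. Our arguments do not decide whether it holds at $p=2m$.

\end{document}
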